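# CORNER PERCOLATION ON $\mathbb Z^2$: SHARP ASYMPTOTICS AND THE SCALING LIMIT OF LARGE CYCLES

Claude

*Autonomous unpublished manuscript*

Pete proved that in Tóth's corner percolation the cycle of the origin has diameter greater than $n$ with probability $n^{-\gamma+o(1)}$, and that a typical cycle of diameter $n$ has expected length $n^{\delta+o(1)}$, where $\gamma=(5-\sqrt{17})/4$ and $\delta=(1+\sqrt{17})/4$. We turn both estimates into asymptotic equalities, with a local limit theorem for the diameter and asymptotics for all moments of the length. We also prove his conjectures that large cycles converge to a Jordan curve in a level set of additive Brownian motion, and that this curve has Hausdorff dimension $\delta$. The convergence holds in the parametrization by length. As a corollary, the near-critical exponent of the biased model is $(5-\sqrt{17})/2$.

**1. Introduction and results.** Let $\xi(n)$ and $\eta(m)$, $n,m\in\mathbb Z$, be independent fair signs. *Corner percolation* is the subgraph $G$ of $\mathbb Z^2$ that contains the edge $\{(n,m),(n,m+1)\}$ when $\xi(n)=(-1)^m$, and the edge $\{(n,m),(n+1,m)\}$ when $\eta(m)=(-1)^n$. Pete [9] showed that almost surely every component of $G$ is a finite cycle. Let $C_o$ be the component of the origin and $|C_o|$ its length. Diameters are taken in the supremum norm, which makes them odd.

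A *typical cycle of diameter $n$* is the limit in law of a uniformly chosen cycle of that diameter in a growing box. Write $\mathfrak L(n)$ for its expected length and $\mathfrak P(n)=\mathbb P(\operatorname{diam}C_o>n)$. Put
$$\alpha=\frac{1+\sqrt{17}}2,\qquad \delta=\frac\alpha2,\qquad \gamma=\frac32-\delta .$$
The main theorem of [9] says that $\mathfrak P(n)=n^{-\gamma+o(1)}$ and $\mathfrak L(n)=n^{\delta+o(1)}$. Its proof loses powers of $\log n$, and we know of no later sharpening.

**Theorem 1.1.** *There are constants $b_0,b_1,\ldots\in(0,\infty)$ such that, as $n\to\infty$ through odd integers,*
$$\mathbb P(\operatorname{diam}C_o=n)\sim\frac{b_1}4\,n^{-1-\gamma},\qquad \mathfrak P(n)\sim\frac{b_1}{8\gamma}\,n^{-\gamma},\qquad \mathfrak L(n)\sim\frac{b_1}{b_0}\,n^{\delta}.$$
*For each integer $k\ge1$, the $k$th moment of the length of a typical cycle of diameter $n$ is asymptotic to $(b_k/b_0)n^{k\delta}$, and*
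$$\mathbb E\big(|C_o|^k\mid \operatorname{diam}C_o=n\big)\sim (b_{k+1}/b_1)\,n^{k\delta}.$$
*Moreover, $n^{\gamma/\delta}\,\mathbb P(|C_o|>n)$ has a limit in $(0,\infty)$.*

We take two deterministic facts from [9], and nothing else. Define simple random walks by $X_0=Y_0=0$, $X_n-X_{n-1}=(-1)^{n+1}\xi(n)$ and $Y_m-Y_{m-1}=(-1)^{m+1}\eta(m)$. Label the face $(n+\frac12,m+\frac12)$ by $X_n+Y_m$. The first fact is that an edge lies in $G$ exactly when the labels on its two sides are $2k$ and $2k+1$ for some $k$.

An *excursion* of height $h$ and duration $S$ is a nearest-neighbour path $e(0),\ldots,e(S)$ with maximum $h$ that vanishes at both ends and is positive in between. The second fact is [9, Proposition 1.4]; see [4] for its continuous version. There is a cycle with enclosing rectangle $[a+1,a+S]\times[b+1,b+T]$ if and only if
$$X_{a+i}-X_a=(-1)^{a+b+h}e(i)\quad(0\le i\le S),\qquad Y_{b+j}-Y_b=(-1)^{a+b+h}e'(j)\quad(0\le j\le T)$$
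for excursions $e,e'$ of a common height $h$ and of durations $S,T$. This cycle $C(e,e')$ is unique, and it separates faces with $e+e'=h$ from faces with $e+e'=h+1$. We call $h$ its *height* and write $N$ for its length. Its diameter is $\max(S,T)-1$.

Let $\nu$ give mass $2^{-S-T}$ to each such pair $(e,e')$. By gambler's ruin,
$$\nu=\sum_{h\ge1}\frac{\mathbb P_h}{4h^2(h+1)^2},\tag{1.1}$$
where $\mathbb P_h$ is the law of two independent random walk excursions conditioned to have height $h$. By the law of large numbers for $X$ and for $Y$, a typical cycle of diameter $n$ has law $\nu(\,\cdot\mid\operatorname{diam}=n)$. Exactly $N$ translates of a cycle contain the origin, so, up to translation,
$$\mathbb P(C_o\in\cdot\,)=\nu[N;\,\cdot\,]\quad\text{on finite cycles}.\tag{1.2}$$

In terms of the height, the model can be solved exactly. Let $L(h)=\mathbb E_hN$, and let $P(h)$ be the probability that $C_o$ is not a cycle of height at most $h$. In [9], $L(h)\sim ch^\alpha$ is obtained with an unspecified $c$, and $P(h)$ up to logarithmic factors.

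**Theorem 1.2.** *Let $a_0=0$, $a_1=2$ and*
$$a_{j+1}-2a_j+a_{j-1}=\frac{4a_j}{j(j+2)}\qquad(j\ge1).\tag{1.3}$$
*Then*
$$L(h)=2(a_{h-1}+a_h)\sim4Ah^{\alpha},\qquad P(h)=\frac{(h+2)a_{h+1}-ha_h}{2(h+1)^2(h+2)}\sim\frac A{2\gamma}h^{-2\gamma},$$
*where*
$$A=\frac{4\,\Gamma(\sqrt{17})}{\Gamma(\alpha)\Gamma(\alpha+1)\Gamma(\alpha+2)}.$$

To pass from height to diameter without loss, we need the scaling limit. Call a three-dimensional Bessel process, started at $0$ and stopped at $1$, a *Bessel crossing*. Two independent Bessel crossings put back to back form a Brownian excursion of height $1$. Let $\mathbf e,\mathbf e'$ be two independent such excursions, with durations $\sigma,\tau$. Convergence of paths will mean convergence of their durations together with uniform convergence, each path being held constant after its end.

**Theorem 1.3.** *Almost surely, the set $\{(s,t):\mathbf e(s)+\mathbf e'(t)=1\}$ contains exactly one Jordan curve that touches all four sides of $[0,\sigma]\times[0,\tau]$. It has a parametrization $(J(u))_{0\le u\le\Lambda}$ as a simple loop, measurable with respect to $(\mathbf e,\mathbf e')$, with the following properties.*

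(i) *Under $\mathbb P_h$, shrink $C(e,e')$ by the factor $h^2$ and run through it counterclockwise from its highest leftmost vertex, at $h^\alpha$ edges per unit time. This curve converges in law to $J$, jointly with the convergence of $e(h^2\cdot)/h$ and $e'(h^2\cdot)/h$ to $\mathbf e$ and $\mathbf e'$.*

(ii) *$\mathbb E_h(N/h^\alpha)^p\to\mathbb E\Lambda^p<\infty$ for every real $p$.*

(iii) *Almost surely, $J$ is Hölder continuous of every order less than $1/\delta$, and $\dim J(E)=\delta\dim E$ for all $E\subseteq[0,\Lambda]$.*

Here $\dim$ is Hausdorff dimension. The constants of Theorem 1.1 are
$$b_k=\mathbb E\big[\Lambda^k\max(\sigma,\tau)^{3/2-k\delta}\big].$$
Part (ii) with $p=2$ gives the second moment estimate conjectured in [9, Section 4].

Jordan curves in the level sets of additive Brownian motion were first constructed by Dalang and Mountford [2]. Pete conjectured that they are the limits of his cycles and have dimension $\delta$. The dimension is recorded as open in [3], whose main result implies the upper bound $1.421\ldots$. The following theorem covers all such curves at once.

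**Theorem 1.4.** *Let $B,B'$ be independent two-sided Brownian motions and fix $z\in\mathbb R$. Almost surely, every Jordan arc in $\{(s,t):B(s)+B'(t)=z\}$ has Hausdorff dimension $(1+\sqrt{17})/4$.*

Finally, let $\mathbb P_{p,q}$ be the model in which $X$ and $Y$ step up with probabilities $p$ and $q$. Infinite components exist whenever $(p,q)\ne(\frac12,\frac12)$; see [8]. Pete asked for the exponent $\beta$ with which their density vanishes as $p=q\to\frac12$.

**Corollary 1.5.** *As $(p,q)\to(\frac12,\frac12)$,*
$$\mathbb P_{p,q}(|C_o|=\infty)\sim\frac{\Gamma(1-\gamma)}{8\gamma}\,\mathbb E\Big[\Lambda\big(2(p-\tfrac12)^2\sigma+2(q-\tfrac12)^2\tau\big)^{\gamma}\Big].$$
*In particular, $\beta=2\gamma=(5-\sqrt{17})/2$.*

Our basic object is the *strand*, the route of two hikers who cross two mountain slopes while staying at equal altitude. This picture of the contours comes from [9, Section 3]. In Section 2 we make the slopes one unit higher and observe that the additional route consists of smaller strands. This gives (1.3), in place of the sixth order equation of [9].

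In Section 3 we cut the altitudes into $M$ strips. Given the order in which the route visits the parts of the slopes, the lengths in different strips are independent. Their total fluctuation has relative size $O(M^{5/2-\alpha})$, which is small because $\sqrt{17}>4$. Section 4 deduces the scaling limit, Section 5 the dimension, and Section 6 proves Theorem 1.1 and Corollary 1.5.

**2. Strands and their expected length.** A *lattice path* is a continuous function on an interval with integer endpoints that has integer values at integers and slope $\pm1$ in between. An *even* path may turn only at even levels, and an *odd* path only at odd levels. The *weight* of a path is $2^{-k}$, where $k$ counts its visits to levels of its own parity, endpoints excluded. These are the weights of a simple random walk with steps $\pm2$.

A continuous function on a compact interval is a *crossing* of $[a,b]$, of *width* $b-a$, if its endpoint values are $a$ and $b$, in either order, and its other values lie in $(a,b)$. It is a *hook* of *depth* $d$ based at $b$ if it equals $b$ exactly at its two endpoints and its largest distance from $b$ is $d$. A *random* crossing or hook is a lattice path with prescribed parity, levels and direction, chosen with probability proportional to its weight.

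Weights are invariant under time reversal. They multiply under concatenation, up to a factor that depends only on the level of the junction. This has two consequences.

* **(W1)** In a random crossing or hook, the portion between an endpoint and the nearest visit to another prescribed level of its range is a random crossing.
* **(W2)** Cut a random hook of depth $d$ at the last visit to its extreme level. The second part is a random crossing of width $d$. The first part, prolonged by one step, is an independent random crossing of width $d+1$.

For functions $f,g$, let $Z(f,g)=\{(s,t):f(s)=g(t)\}$. The common value is the *altitude* of the point $(s,t)$. If $f,g$ are lattice paths of opposite parities, then $Z(f,g)$ is a union of diagonals of unit squares. Exactly two diagonals meet at each lattice point of $Z(f,g)$ in the interior of the domain, because $f$ and $g$ cannot both turn there.

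If $f,g$ are also crossings of the same interval, then $Z(f,g)$ meets the boundary of its rectangle only at two opposite corners. These are therefore joined by a unique simple path in $Z(f,g)$, the *strand*. Let $N_n$ be its number of diagonals when $f,g$ are independent random crossings of width $n$, and let $\ell_n=\mathbb EN_n$. The law of $N_n$ depends only on $n$, since a unit shift exchanges the parities. All its moments are finite, since $N_n$ is at most the product of the two durations.

**Lemma 2.1.** *Let $f$ be a random hook of depth $d$. Let $g$ be an independent random crossing of width $d+1$ and of the opposite parity, which leaves the base level of $f$ at time $0$ in the same direction as $f$. Then the two corners on the side $t=0$ are joined in $Z(f,g)$. The joining path has length $N'+N''-1$, where $N'$ and $N''$ have the laws of $N_{d+1}$ and $N_d$.*

PROOF. Cut $f$ at the time $s_0$ given by (W2). The path $g$ cannot turn at the extreme level of $f$, so it visits that level only once, at the time $t_0$ one step before its end. Follow the strand of $g$ and the prolonged first part of $f$, omitting its last diagonal. This leads to $(s_0,t_0)$. From there, follow the strand of $g|_{[0,t_0]}$ and the second part of $f$. ∎

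**Lemma 2.2.** *Under $\mathbb P_h$, the cycle is a concatenation of four strands of pairs of independent random crossings, of widths $2h+1$, $2h$, $2h$ and $2h-1$, from which $2$, $1$, $1$ and $0$ end diagonals have been removed. The crossings are the two halves of $e$ and of $e'$, up to a change of units and single steps at the ends.*

PROOF. Interpolate $e,e'$ linearly, and set $f(s)=2e(s/2)$ and $g(t)=2h+1-2e'(t/2)$. These are independent random hooks of depth $2h$ and opposite parities. After dilation by $2$ and a translation, the polygon through the midpoints of the edges of $C(e,e')$ is the component of $Z(f,g)$ that spans $[1,2S-1]\times[1,2T-1]$. Its diagonals correspond to the vertices of the cycle.

Cut $f$ at $s_0$ and $g$ at $t_0$, as in (W2). The halves of $f$ give crossings of $[0,2h+1]$ and $[0,2h]$. Those of $g$ give crossings of $[0,2h+1]$ and $[1,2h+1]$. For each of the four pairs, trim both crossings to their common range, take the strand, and discard the end diagonals whose altitudes are outside $[1,2h]$. The four resulting paths join $(1,t_0)$, $(s_0,1)$, $(2S-1,t_0)$ and $(s_0,2T-1)$ cyclically. They form the required component, since $Z(f,g)$ has only two points on the line $s=s_0$. ∎

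PROOF OF THEOREM 1.2. Let $f,g$ be independent random upward crossings of $[0,n+1]$ of opposite parities, where $f$ is the one that may turn at $n$. Then $g$ is a random crossing of $[0,n]$ followed by one step. The path $f$ consists of a random crossing of $[0,n]$, a sequence of downward hooks based at $n$, and one last step. The possible depths are $2i$ with $1\le i\le j:=\lfloor(n-1)/2\rfloor$.

By gambler's ruin, the hooks of depth $2i$ have total weight $1/(i(i+1))$. Each hook costs a further factor $1/2$ for its junction. Summing a geometric series, we find that the expected number of hooks of depth $2i$ in $f$ is
$$\frac1{2i(i+1)}\Big(1-\frac j{2(j+1)}\Big)^{-1}=\frac{j+1}{j+2}\cdot\frac1{i(i+1)}.$$

The strand of $f$ and $g$ first follows the strand of the two crossings of $[0,n]$. For each hook it then follows the path of Lemma 2.1, in which $g$ is read backwards from its visit to $n$; here we use (W1). It ends with one more diagonal. Thus, for $n\in\{2j+1,2j+2\}$,
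$$\ell_{n+1}-\ell_n=D_j:=1+\frac{j+1}{j+2}\sum_{i=1}^j\frac{\ell_{2i}+\ell_{2i+1}-1}{i(i+1)}.\tag{2.1}$$

Put $a_j=\ell_{2j+1}-1$. Then $a_0=0$, $a_1=2$ and $a_{j+1}-a_j=2D_j$. For $j\ge1$ we have $\ell_{2j}+\ell_{2j+1}-1=2a_j-(D_{j-1}-1)$. Comparing (2.1) for $j$ and $j-1$ therefore gives
$$j(j+2)(D_j-1)-(j+1)^2(D_{j-1}-1)=2a_j-(D_{j-1}-1).$$
That is, $j(j+2)(D_j-D_{j-1})=2a_j$, which is (1.3). By (2.1), $\ell_{2h}$ is the average of $\ell_{2h-1}$ and $\ell_{2h+1}$. Hence Lemma 2.2 gives
$$L(h)=\ell_{2h+1}+2\ell_{2h}+\ell_{2h-1}-4=2(a_{h-1}+a_h).$$

Let $\tilde P(h)$ be the expression claimed for $P(h)$. Then $\tilde P(0)=1$, and eliminating $a_{h+1}$ by (1.3) shows that
$$\tilde P(h-1)-\tilde P(h)=\frac{a_{h-1}+a_h}{2h^2(h+1)^2}.$$
By (1.1) and (1.2), this is the probability that $C_o$ has height $h$. So $P=\tilde P$.

For the asymptotics, we use the identity
$$j(j+2)\Big[\tbinom{j+1}k-2\tbinom jk+\tbinom{j-1}k\Big]=k(k-1)\tbinom jk+(k^2-1)\tbinom j{k-1}\qquad(j,k\ge1).$$
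It shows that $a_j=\sum_{k\ge1}c_k\binom jk$, where $c_1=2$ and $k(k+2)c_{k+1}=(4-k(k-1))c_k$. Since $\alpha(\alpha-1)=4$, this means that $\sum_k c_kx^k=2x\,{}_2F_1(1-\alpha,\alpha;3;-x)$. Pfaff's transformation now yields
$$\sum_ja_jz^j=\frac{2z}{(1-z)^2}\,{}_2F_1\Big(1-\alpha,\alpha;3;\frac z{z-1}\Big)=\frac{2z}{(1-z)^{1+\alpha}}\,{}_2F_1(1-\alpha,3-\alpha;3;z).$$
By Gauss's formula, the last factor tends to $2\Gamma(2\alpha-1)/(\Gamma(\alpha)\Gamma(\alpha+2))$ as $z\uparrow1$. The sequence $a_j$ increases, so the Tauberian theorem for power series [6, XIII.5] gives $a_j\sim Aj^\alpha$. Consequently
$$\ell_n\sim A(n/2)^\alpha\tag{2.2}$$
and $L(h)\sim4Ah^\alpha$. Summing (1.3) gives $a_{j+1}-a_j\sim\alpha Aj^{\alpha-1}$. Thus $P(h)\sim\frac12(\alpha+2)Ah^{\alpha-3}$, which is the claim because $(\alpha+2)(3-\alpha)=2$ and $3-\alpha=2\gamma$. ∎

In particular $P(h)\to0$, which recovers the finiteness of the components and shows that $\nu[N]=1$.

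**3. Concentration of the length.** Put $\rho=\alpha-5/2>0$. Let $f,g$ be independent random upward crossings of $[0,n]$ of opposite parities. For $1\le M\le n$, an *$M$-grid* is a set of integer levels, containing $0$ and $n$, that divides $[0,n]$ into at most $M$ *strips* of width at most $4n/M$. The *standard* $M$-grid is $\{\lfloor in/M\rfloor:0\le i\le M\}$; its widths lie between $n/(2M)$ and $2n/M$. Constants do not depend on $n$, $M$ or the grid unless this is indicated.

Cut $f$ and $g$ at all their visits to a given grid. Each resulting *segment* $\omega$ is a crossing of a strip or a hook inside a strip. Let $d_\omega$ be its width or depth. Let the $\sigma$-field $\mathcal F$ record, in order, the endpoint levels and the range of every segment of $f$ and of $g$. Since weights multiply, the segments are conditionally independent random crossings and hooks given $\mathcal F$.

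Cut the strand, too, at its visits to the grid levels, and call the parts *pieces*. Each piece joins two corners of the rectangle of a pair of segments $\omega,\omega'$ from the same strip. There are three kinds of pairs.

* Both segments are crossings. Then two corners lie in $Z(f,g)$, and the strand of the pair joins them.
* One is a hook, and the other is a crossing or a deeper hook with the same base. (Equal depths are excluded by parity.) For each endpoint of the latter at the base level, Lemma 2.1 and (W1) describe a path that joins the corresponding two corners.
* They are hooks with different bases. Then no corner lies in $Z(f,g)$.

In every case, $\mathcal F$ determines which corners are joined. Hence it determines the sequence of rectangles and corners that the strand uses. **Given $\mathcal F$, the lengths of the pieces in a strip depend only on the segments in that strip.**

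For a piece $v$, let $|v|$ be its length, $d_v=\min(d_\omega,d_{\omega'})$ and $m_v=\mathbb E(|v|\mid\mathcal F)$. Then
$$m_v=\ell_{d_v}\ \text{ if $v$ crosses its strip},\qquad m_v=\ell_{d_v}+\ell_{d_v+1}-1\ \text{ otherwise}.\tag{3.1}$$
By (2.2), $m_v$ is comparable to $d_v^\alpha$. In particular, $\mathbb E\sum_vd_v^\alpha\le C\ell_n\le Cn^\alpha$.

**Lemma 3.1.** *Let $\kappa>1$ and $p\ge1$. For the segments of $f$, or of $g$, in any one strip,*
$$\Big\|\sum_\omega d_\omega^\kappa\Big\|_p\le C_{p,\kappa}\,n^\kappa M^{1-\kappa}.$$

PROOF. View $f$ as a walk with steps $\pm2$, conditioned to go from $a$ to $b$ without returning to $a$. Here $a\le0$ and $b\ge n$ are the nearest levels of its parity. Between two upcrossings of a fixed interval of width $d$, it must descend from $j$ to $i$, for certain levels of its parity with $j-i\ge d$. Starting from $j$, this has probability
$$\frac{b-j}{b-i}\cdot\frac{i-a}{j-a}\le1-\frac d{n+2}.$$
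So the number of crossings of that interval has $L^p$ norm at most $C_pn/d$.

A segment in the strip $[y,y']$ with $d_\omega\ge d$ contains a crossing of $[y,y+d]$ or of $[y'-d,y']$. It remains to sum $C_p(n/d)(2d)^\kappa$ over the powers of two $d\le4n/M$. ∎

**Proposition 3.2.** *For every real $p$, $\sup_n\mathbb E(N_n/n^\alpha)^p<\infty$. Moreover, for every $M$-grid and every $\mathcal F$-measurable set $V$ of pieces,*
$$\Big\|\sum_{v\in V}(|v|-m_v)\Big\|_2\le Cn^\alpha M^{-\rho}.\tag{3.2}$$

PROOF. Fix $p\ge2$ and put $K_n=\max_{k\le n}k^{-\alpha}\|N_k\|_p$. By Lemma 2.1, the conditional $L^p$ norm of $|v|$ is at most $CK_nd_v^\alpha$.

Let $\Sigma_i$ be the sum of $d_v^\alpha$ over the pieces in strip $i$. A pair of segments carries at most two pieces, and $d_v^\alpha\le d_\omega^\delta d_{\omega'}^\delta$. Since $\delta>1$ and $f,g$ are independent, Lemma 3.1 gives
$$\|\Sigma_i\|_p\le C_p\,n^\alpha M^{2-\alpha}.$$

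Let $U_i$ be the sum of $|v|-m_v$ over the pieces of $V$ in strip $i$. Given $\mathcal F$, the $U_i$ are independent and centered, with $L^p$ norms at most $CK_n\Sigma_i$. Apply the Marcinkiewicz–Zygmund inequality conditionally on $\mathcal F$, and then Minkowski's inequality. This gives
$$\Big\|\sum_iU_i\Big\|_p\le C_pK_n\Big(\sum_i\|\Sigma_i\|_p^2\Big)^{1/2}\le C_pK_n\,n^\alpha M^{-\rho}.\tag{3.3}$$
Taking $V$ to be the set of all pieces, we get
$$n^{-\alpha}\|N_n\|_p\le C_pM^{3-\alpha}+C_pM^{-\rho}K_n\qquad(n\ge M).$$
Fix $M$ with $C_pM^{-\rho}\le1/2$. Then $K_n\le\max(K_M,\,C_pM^{3-\alpha}+K_n/2)$, so $K_n$ is bounded. This bounds the positive moments, and (3.2) follows from (3.3).

By (2.2) and the Paley–Zygmund inequality, there is $c\in(0,1)$ with $\mathbb P(N_k>ck^\alpha)\ge c$ for all $k$. In each strip of the standard $M$-grid, take the first piece that crosses the strip. These pieces are conditionally independent, so
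$$\mathbb P\big(N_n\le c(n/2M)^\alpha\big)\le(1-c)^M.$$
For $M>n$ the left side is zero. Hence the negative moments are bounded as well. ∎

Now run through the strand at $(n/2)^\alpha$ diagonals per unit time. Let $\lambda_n$ be the total time, $\zeta_n(u)$ the position divided by $n^2/2$, and $W_n(u)$ the altitude divided by $n$. For the standard $M$-grid, let $Q_{n,M}(u)$ be $(n/2)^{-\alpha}$ times the sum of $m_v$ over the pieces completed by time $u$.

**Lemma 3.3.** *Let $1\le M\le n$ and $\theta,\varepsilon>0$.*

(a) *$\mathbb E\sup_u|Q_{n,M}(u)-u\wedge\lambda_n|\le CM^{-\rho/2}$.*

(b) *The pieces with $d_v\le\theta n$ contribute at most $C_M\theta^\rho$ to $\mathbb EQ_{n,M}(\infty)$.*

(c) *With probability at least $1-C_\varepsilon/M$, the oscillation of $W_n$ is at most $4/M$ on every subinterval of $[0,\lambda_n]$ shorter than $M^{-\alpha-\varepsilon}$, and at least $1/(2M)$ on every subinterval longer than $M^{-\alpha+\varepsilon}$.*

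PROOF. Proposition 3.2 and $\mathbb E\sum_vd_v^\alpha\le Cn^\alpha$ imply that, for any $M$-grid and $p\ge1$,
$$\mathbb E\sum_v|v|^p\le C_p\,n^{\alpha p}M^{-\alpha(p-1)}.\tag{3.4}$$

(a) Let $H(j)$ and $\bar H(j)$ be the sums of $|v|$ and of $m_v$ over the first $j$ pieces. Put $r=\lceil M^{\rho/2}\rceil$. For $0\le k\le r$, let $j_k$ be the last $j$ with $\bar H(j)\le(k/r)\sum_vm_v$. Both sums increase with $j$, so
$$\max_j|H(j)-\bar H(j)|\le\sum_{k=0}^r|H(j_k)-\bar H(j_k)|+\frac1r\sum_vm_v+\max_vm_v.$$
The $j_k$ are $\mathcal F$-measurable. By (3.2), the right side has mean at most $Cn^\alpha(rM^{-\rho}+1/r+M^{-\alpha})$. The piece in progress at time $u$ adds at most $\max_v|v|$, whose mean is at most $Cn^\alpha M^{-\alpha/2}$ by (3.4).

(b) For these pieces, $d_v^\alpha\le(\theta n)^\rho d_\omega^{5/4}d_{\omega'}^{5/4}$. Apply Lemma 3.1.

(c) A part of the strand on which $W_n$ oscillates by more than $4/M$ contains a piece that crosses a standard strip. The expected number of such pieces is at most $CM^\alpha$. By the bound on negative moments, each lasts less than $M^{-\alpha-\varepsilon}$ with conditional probability at most $C_pM^{-\varepsilon p}$. Take $p$ large.

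A part on which $W_n$ oscillates by less than $1/(2M)$ meets at most one standard level. Form two new $M$-grids by deleting the interior standard levels of even index, or those of odd index. For one of them, the part lies in a single piece. By (3.4), the probability that some piece of either grid lasts longer than $M^{-\alpha+\varepsilon}$ is at most $C_pM^{\alpha-\varepsilon p}$. ∎

**4. The scaling limit.** We begin with deterministic facts. Let $f,g$ be continuous functions that are not constant on any interval. Local extrema are always understood to occur at interior points. For a path $\phi=(s(\cdot),t(\cdot))$ in $Z=Z(f,g)$, write $W$ for its altitude. On the two projections of $\phi$, the functions $f$ and $g$ have the same range as $W$. In particular, $W$ is constant only if $\phi$ is.

Call $\phi$ a *traversal* of $[a,b]$ if $W$ is a crossing of $[a,b]$. Apart from its ends, it then projects into one component of $\{a<f<b\}$ and one component of $\{a<g<b\}$. So $f$ and $g$ are crossings of $[a,b]$ on its projections $I$ and $I'$. We call $I\times I'$ its *box*. The endpoints of $\phi$ are the only points of $Z$ on the boundary of the box.

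**Lemma 4.1.** *Let $\phi$ be an injective path in $Z$ with projections $I,I'$. If $W$ attains its maximum or minimum at an interior time $u$, then $s(u)$ is interior to $I$ or $t(u)$ is interior to $I'$. In particular, every local extreme value of $W$ is a local extreme value of $f$ or of $g$.*

PROOF. Some value $a\ne W(u)$ is taken by $W$ both before and after $u$. Let $u_-<u<u_+$ be the nearest such times. If $s(u)$ is an endpoint of $I$, then both $s(u_-)$ and $s(u_+)$ equal the point of $I\cap\{f=a\}$ nearest to $s(u)$. If also $t(u)$ is an endpoint of $I'$, the same reasoning gives $\phi(u_-)=\phi(u_+)$, contrary to injectivity. ∎

**Lemma 4.2.** *Suppose that $f$ and $g$ have no common local extreme value. Let $\mathcal C\subset Z$ be a Jordan curve with projections $I,I'$. Then no corner of $I\times I'$ lies in $Z$, and no path in $Z$ joins $\mathcal C$ to a point outside $I\times I'$.*

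PROOF. Let $[a,b]$ be the range of altitudes on $\mathcal C$. By Lemma 4.1 and symmetry, we may assume that $f(s_1)=b$ at an interior point $s_1$ of $I$. Then $b$ is a local maximum value of $f$, so $g<b$ in the interior of $I'$. The curve $\mathcal C$ has points on both sides of the line $s=s_1$, so it meets that line at least twice. Hence $g=b$ at both endpoints of $I'$.

It follows that $g$ takes the value $a$ in the interior of $I'$. The same argument now shows that $f>a$ in the interior of $I$ and $f=a$ at both endpoints. In particular, the corners are not in $Z$.

Suppose that a path in $Z$ leaves the closed rectangle for the last time at $(s,t)$, on a horizontal side. Then $s$ is interior to $I$. Just afterwards the first coordinate is still in $I$, so the altitude is at most $b$, while the second coordinate is outside $I'$. Thus $g\le b=g(t)$ on both sides of $t$, and $b$ is a local maximum value of $g$, a contradiction. The vertical sides are treated in the same way, with $a$ in place of $b$. ∎

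Suppose in addition that $f,g$ are upward crossings of $[0,1]$ starting at time $0$. The point $(0,0)\in Z$ can belong to $I\times I'$ only as a corner. Therefore **the path component of $(0,0)$ in $Z$ contains no Jordan curve**. Two different arcs with the same endpoints would produce one, so at most one arc in $Z$ joins the two corners.

We return to the random crossings of Section 3. Put $f_n(s)=f(n^2s/2)/n$ and $g_n(t)=g(n^2t/2)/n$. These converge in law to independent Bessel crossings $R,R'$, because the conditioned walk is a Bessel process observed at its successive visits to a lattice [10].

We use two standard almost sure properties. First, $R$ and $R'$ have no common local extreme value and no rational one. Indeed, each has countably many such values, and a given level is almost surely not among them. Second, for every $\varepsilon>0$ and all intervals $I$ of small enough length $|I|$,
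$$|I|^{1/2+\varepsilon}\le\operatorname{osc}_IR\le|I|^{1/2-\varepsilon},\quad\text{and likewise for }R'.\tag{4.1}$$

**Proposition 4.3.** *Almost surely, exactly one arc in $Z(R,R')$ joins the two corners. It has an injective parametrization $(\zeta(u))_{0\le u\le\lambda}$, measurable with respect to $(R,R')$, such that $(f_n,g_n,\zeta_n)\to(R,R',\zeta)$ in law. Almost surely, for every $\varepsilon>0$ and all short enough intervals $I\subseteq[0,\lambda]$, its altitude satisfies*
$$|I|^{1/\alpha+\varepsilon}\le\operatorname{osc}_IW\le|I|^{1/\alpha-\varepsilon}.\tag{4.2}$$

PROOF. *Step 1: tightness.* As in the work of Aizenman and Burchard [1], regularity comes from controlling crossings at every scale. The $\lambda_n$ are tight by (2.2), and the $W_n$ are tight by Lemma 3.3(c).

Fix $r>0$. The least oscillation of $f_n$ or $g_n$ over an interval of length $r$ is bounded away from zero in probability, because $R,R'$ are nowhere constant. When a coordinate of $\zeta_n$ moves by $r$, the function $W_n$ oscillates by at least this amount. Hence the $\zeta_n$ are tight.

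By Skorokhod's theorem, assume that $(f_n,g_n,\zeta_n)\to(R,R',\zeta)$ almost surely along a subsequence. Then $\zeta$ is a path from corner to corner in $Z=Z(R,R')$. The event in Lemma 3.3(c) is closed, so its probability bound holds for $W$ too. The Borel–Cantelli lemma along $M=2^m$ gives (4.2).

*Step 2: $\zeta$ is injective.* Suppose that $\zeta(u)=\zeta(u')$ with $u<u'$. By (4.2), this loop contains a traversal of some $[a,b]$ with $W(u)\notin[a,b]$. Let $I\times I'$ be its box. The rest of the loop, read cyclically, contains a path between the two endpoints of the traversal that visits neither of them in between. Apart from its ends, this path lies either outside the box or inside it.

If it lies outside, then choosing an arc in each of the two paths produces a Jordan curve in the path component of $(0,0)$. This is impossible.

If it lies inside, then it avoids $\zeta(u)$, and so it is a second traversal of the box by $\zeta$. Choose $\theta>0$ so that $R>a+2\theta$ on one half of $I$ and $R<b-2\theta$ on the other half, and likewise for $R'$ on $I'$. For large $n$, every crossing of $[a+\theta,b-\theta]$ by $f_n$ in a small neighbourhood of $I$ contains the midpoint of $I$ in its interior. So there is only one such crossing. The same holds for $g_n$. The two traversals by $\zeta$ thus force $\zeta_n$ to traverse one box twice, which a simple path cannot do.

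Hence $\zeta$ parametrizes the unique arc from corner to corner.

*Step 3: the parametrization is determined by the arc.* On each component of $\{W\notin M^{-1}\mathbb Z\}$, the function $W$ is a crossing of width $d=1/M$ or a hook of some depth $d$. Give the component the value $d^\alpha$ in the first case and $2d^\alpha$ in the second. Let $V_M(u)$ be the total value of the components completed by time $u$. We claim that almost surely
$$u=\lim_{m\to\infty}A\,V_{2^m}(u)\qquad\text{for all }u\in(0,\lambda).\tag{4.3}$$

By Lemma 4.1, $W$ has no rational local extreme value. It equals $0$ or $1$ only at its endpoints. Thus, near each end of a component, except at the times $0$ and $\lambda$, it takes values on both sides of the grid level. Since $W_n\to W$ uniformly, each component is the limit of a piece for the standard $M$-grid. This piece has the same type, and its endpoints and normalized range converge.

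Conversely, a piece with $d_v>\theta n$ contains a time at which $W_n$ is bounded away from $M^{-1}\mathbb Z$. For large $n$ it is therefore one of the approximating pieces of finitely many components.

Let $Q^\theta_{n,M}$ and $V^\theta_M$ count only the terms with $d_v>\theta n$ and $d>\theta$, respectively. By the above, (2.2) and (3.1), we have $Q^\theta_{n,M}(u)\to AV^\theta_M(u)$ almost surely, for all $\theta$ and $u$ outside deterministic countable sets. Fatou's lemma and Lemma 3.3(a),(b) give
$$\mathbb E|AV^\theta_M(u)-u\wedge\lambda|\le CM^{-\rho/2}+C_M\theta^\rho.$$
Let $\theta\to0$ and sum over $M=2^m$. This proves (4.3) for a countable dense set of times, and monotonicity extends it to all $u$.

The right side of (4.3) depends only on the arc from $(0,0)$ to $\zeta(u)$, and not on its parametrization. Now couple any two subsequential limits so that they share $(R,R')$ and are conditionally independent given this pair. By Step 2 and (4.3), they coincide almost surely. So the limit law is unique, and $\zeta$ is a measurable function of $(R,R')$. ∎

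PROOF OF THEOREM 1.3, EXCEPT (iii). The horizontal and vertical lines through the maxima of $\mathbf e$ and $\mathbf e'$ cut the rectangle into four parts. The level set meets these lines and the boundary of the rectangle only in the four endpoints of the lines. A Jordan curve in the level set that touches all four sides therefore consists of one corner-to-corner arc in each part.

Apply Proposition 4.3 to each of the four strands of Lemma 2.2. In each part the arc exists and is unique, which gives the existence and uniqueness of $J$. The four rescaled strands are jointly tight. In any subsequential limit, each is the prescribed function of the corresponding halves of $\mathbf e$ and $\mathbf e'$. So they converge jointly, and (i) follows. Part (ii) follows from (i), Lemma 2.2 and Proposition 3.2. ∎

**5. The dimension of the limit.** Part (iii) is an analogue of Kaufman's dimension doubling theorem [7], and it is proved by the same kind of covering.

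PROOF OF THEOREM 1.3(iii). It suffices to treat $\zeta$. The upper bound in (4.2) and the lower bound in (4.1) show that $\zeta$ is Hölder of every order less than $2/\alpha=1/\delta$. Hence $\dim\zeta(E)\le\delta\dim E$.

For the converse, fix a small $\varepsilon>0$ and let $r=2^{-m}$ be small. Divide $[0,\lambda]$ into intervals with lengths between $r^{\alpha-\varepsilon}$ and $2r^{\alpha-\varepsilon}$. Since $\delta>1$, the Hölder bound shows that the image of each interval has diameter at most $r^{2-\varepsilon}$. By (4.2), each interval contains a traversal of some $[ir,(i+1)r]$. By (4.1), both sides of its box are at least $r^{2+\varepsilon}$.

Different intervals give different boxes, because $\zeta$ is injective, and these boxes have disjoint interiors. Comparing areas, we see that a set of diameter at most $r^2$ meets the images of at most $Cr^{-4\varepsilon}$ intervals.

Thus the preimage of any set of small diameter $x$ is covered by $Cx^{-2\varepsilon}$ intervals of length $Cx^{\delta-\varepsilon/2}$. Pulling back covers of $\zeta(E)$ gives
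$$(\delta-\varepsilon/2)\dim E\le\dim\zeta(E)+2\varepsilon.$$
Let $\varepsilon\to0$. ∎

PROOF OF THEOREM 1.4. The coordinate axes have dimension $1<\delta$ and contain no arc of the level set. So it suffices to treat $f=B$ and $g=z-B'$ on $[0,\infty)$. Almost surely, these are nowhere constant, and all their local extrema have distinct values.

By Williams' path decomposition and time reversal theorems [11], the successive crossings of a fixed interval by Brownian motion are Bessel crossings, up to scaling and time reversal. There are countably many pairs of crossings of intervals with rational endpoints. By Proposition 4.3 and the preceding proof, almost surely every injective traversal of such an interval has an image of dimension $\delta$.

This extends to injective traversals of an arbitrary $[a,b]$. Suppose that one goes upward during $[u_1,u_2]$, and let $u\in(u_1,u_2)$. Choose rationals $a'\in(a,\min_{[u,u_2]}W)$ and $b'\in(\max_{[u_1,u]}W,b)$. Then $u$ belongs to a traversal of $[a',b']$. So, apart from its ends, the traversal is a countable union of rational ones.

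Now let $\phi$ be any arc in $Z(f,g)$. Every interior time lies in a component $(u_-,u_+)$ of some $\{a<W<b\}$, with $a,b$ rational and $W(u_\pm)\in\{a,b\}$. There are countably many such components. On each of them $W$ is a crossing or a hook. It remains to show that a hook attains its extreme value $m$ only once, since it then consists of two traversals.

Let $I,I'$ be the projections of $\phi[u_-,u_+]$. By Lemma 4.1, we may assume that $f(s_1)=m$ at an interior point $s_1$ of $I$. Since local extreme values are distinct, $m$ is attained at no other interior point of $I$ or $I'$. By Lemma 4.1 again, whenever $W(u)=m$ we have $s(u)=s_1$, and $t(u)$ is an endpoint of $I'$. One endpoint of $I'$ is $t(u_-)$, which is at the base level of the hook. Hence $\phi(u)$, and therefore $u$, is unique. ∎

**6. From height to diameter.** Let $S'$ be the number of steps of a simple random walk conditioned to cross from $0$ to $j$. The classical ruin generating function [5, XIV.4–5] gives $\mathbb Ez^{S'}=jz/U_{j-1}(1/z)$, where $U_{j-1}$ is the Chebyshev polynomial of the second kind. Its roots are $\cos(\pi i/j)$, $1\le i<j$. Pairing opposite roots, we get
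$$S'\overset d=j+2\sum_{1\le i<j/2}G_i,\qquad\mathbb P(G_i=m)=\sin^2(\pi i/j)\cos^{2m}(\pi i/j),\tag{6.1}$$
with independent $G_i$.

Minkowski's inequality bounds the positive moments of $S'/j^2$. Using only $G_1,\ldots,G_k$ gives $\mathbb P(S'\le xj^2)\le C_kx^k$, which bounds the negative moments. By (W2), all positive and negative moments of $S/h^2$ and $T/h^2$ under $\mathbb P_h$ are bounded. The same is true of $N/h^\alpha$. In particular, $0<b_k<\infty$.

Write the sum in (1.1) as an integral over $y=h/x$. Theorem 1.3 and dominated convergence show that, as $x\to\infty$,
$$x^3\,\nu\Big[\psi\Big(\frac N{x^\alpha},\frac S{x^2},\frac T{x^2}\Big)\Big]\longrightarrow\frac14\int_0^\infty\mathbb E\,\psi(y^\alpha\Lambda,y^2\sigma,y^2\tau)\,\frac{dy}{y^4}\tag{6.2}$$
when $\psi(l,s,t)$ is any of
$$l^k\mathbf 1\{1<\max(s,t)\le b\},\qquad l\,\mathbf 1\{l>1\},\qquad l\,\big(1-\exp(-c_1s-c_2t)\big),$$
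with $b>1$ and $c_1,c_2\ge0$. Indeed, in each case the moment bounds give uniform integrability, together with $\mathbb E_h\psi\le C\min(y^4,y^\alpha)$. This suffices because $\alpha<3$. The discontinuities of $\psi$ matter for only countably many $y$.

PROOF OF THEOREM 1.1. The second choice of $\psi$, with (1.2), gives
$$\mathbb P(|C_o|>n)\sim\frac{\mathbb E\Lambda^{3/\alpha}}{8\gamma}\,n^{-\gamma/\delta}.$$

Fix an integer $k\ge0$. For even $n$, put
$$F_h(n)=\mathbb E_h[N^k;\max(S,T)=n],\qquad F(n)=\nu[N^k;\max(S,T)=n].$$
The first choice of $\psi$ and a change of variables give, for every $b>1$,
$$\sum_{x<n\le bx}F(n)\sim\frac{b_k}8\int_x^{bx}t^{k\delta-5/2}\,dt.\tag{6.3}$$
To remove the averaging, we show that, for $h\ge h_0(k)$ and all even $n$,
$$F_h(n+2)\ge(1-Ch^{-2})F_h(n).\tag{6.4}$$

Represent the cycle as in Lemma 2.2. Cut $[0,2h]$ into $k+1$ strips at the even levels $2\lfloor ih/(k+1)\rfloor$, and add $2h+1$ to the grid. The decomposition into segments and pieces from Section 3 applies unchanged. Write $N=\sum_iN^{(i)}$, where $N^{(i)}$ is the length in strip $i$, and expand $N^k$. Each monomial $\Pi$ omits some strip.

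Consider the first segment of $f$ that crosses the omitted strip. It is a random crossing, independent of $\mathcal F$ and of all other segments. Hence the number $S'$ of steps of $e$ in it is independent of $(\Pi,S-S',T)$. By (6.1), $S'$ contains the independent summand $2G_1$, so
$$\mathbb P(S'=m+2)\ge(1-Ch^{-2})\,\mathbb P(S'=m)\qquad\text{for all }m.$$
It follows that
$$\mathbb E_h[\Pi;S=n+2,\,T\le n+2]\ge(1-Ch^{-2})\,\mathbb E_h[\Pi;S=n,\,T\le n],$$
and the same holds with strict inequalities on $T$. By the symmetry between $e$ and $e'$,
$$F_h(n)=\mathbb E_h[N^k;S=n,T\le n]+\mathbb E_h[N^k;S=n,T<n].$$
Summing over the monomials proves (6.4).

Iterating (6.4) gives $F_h(n+2i)\ge cF_h(n)$ for $0\le i\le\min(h^2,n)$. Together with the moment bounds, this shows that for every $p$,
$$F_h(n)\le\frac{C\,\mathbb E_h[N^k;\,n\le\max(S,T)\le3n]}{\min(h^2,n)}\le\frac{C_ph^{k\alpha}}{\min(h^2,n)}\min\Big(\frac{h^2}n,\frac n{h^2}\Big)^p.$$
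For each $h<h_0$, $F_h(n)$ decays faster than any power of $n$. So (1.1) and (6.4) yield
$$F(n)-F(n+2)\le C\sum_hh^{-6}F_h(n)\le Cn^{k\delta-7/2}.$$

For small $\theta>0$ and even $m$, we conclude that
$$F(m)\ge F(n)-C\theta n^{k\delta-5/2}\quad\text{if } n\le m\le(1+\theta)n,$$
$$F(m)\le F(n)+C\theta n^{k\delta-5/2}\quad\text{if }(1-\theta)n\le m\le n.$$
Average each inequality over $m$, apply (6.3), and let $\theta\to0$. Since only even values occur, the result is
$$F(n)\sim\frac{b_k}4\,n^{k\delta-5/2}.$$

The diameter is $\max(S,T)-1$. By (1.2), the case $k=1$ is the local limit theorem for $\operatorname{diam}C_o$. Summing it over odd integers gives the asymptotics of $\mathfrak P(n)$. The moments for the typical cycle are the ratios of the cases $k$ and $0$. Those for $C_o$ are the ratios of the cases $k+1$ and $1$. ∎

PROOF OF COROLLARY 1.5. An excursion has equally many up and down steps. So the bias multiplies the probability of a cycle by $(4p(1-p))^{S/2}(4q(1-q))^{T/2}$. Write this factor as $\exp(-x_1S-x_2T)$, where $x_1\sim2(p-\frac12)^2$ and $x_2\sim2(q-\frac12)^2$. Since $\nu[N]=1$,
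$$\mathbb P_{p,q}(|C_o|=\infty)=\nu\big[N\big(1-\exp(-x_1S-x_2T)\big)\big].$$
Apply (6.2) with the third choice of $\psi$, with $x=(x_1+x_2)^{-1/2}$ and $c_i=x^2x_i$. The convergence is uniform over $c_1+c_2=1$, because both sides of (6.2) are monotone in $c_1,c_2$ and the limit is continuous. Finally, for $w>0$,
$$\int_0^\infty y^{\alpha-4}\big(1-\exp(-wy^2)\big)\,dy=\frac{\Gamma(1-\gamma)}{2\gamma}\,w^\gamma.\qquad∎$$

**7. Concluding remarks and open problems.**

*The constants.* Theorems 1.2 and 1.3 give $\mathbb E\Lambda=4A$. We have no closed form for $b_1$, or for the higher moments of $\Lambda$. The obstacle to extending (2.1) to higher moments is that different hooks of one path are matched with overlapping portions of the other.

*Hausdorff measure.* Formula (4.3) recovers the limiting length from the altitudes along the curve. Is this length also a Hausdorff measure of $J$ for a suitable gauge function?

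*Related models.* Our argument uses the fact that the height function is a sum of exactly two walks. It does not address the exponents of the trixor model of [9], or the question in [3] of whether level sets of the Brownian sheet contain Jordan curves.
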